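\documentclass[leqno,11pt,a4paper]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\RR{\mathbb{R}}
\def\NN{\mathbb{N}}
\def\Sp{\mathbb{S}^{n-1}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cC{\mathcal{C}}
\def\dint{\textup{d}}
\def\lan{\langle}
\def\ran{\rangle}

\begin{document}

\title{\bfseries Proximity of lines and uniaxial order in Onsager's model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Onsager's free energy for a fluid of long thin rods is the sum of an entropy and an excluded-volume term. Its minimizers have been assumed to be axially symmetric since 1949. We prove that they are, at every concentration and in every dimension $n\ge3$: a minimizer is either uniform or a strictly increasing function of $|\lan u,e\ran|$ for some axis $e$. The excluded-volume term is the proximity of a line process, and hence the second intrinsic volume of an associated zonoid. We move the variational problem from the directional distribution to its potential, where a sign argument for power series applies in all orthonormal frames. We also show that the minimizers are totally ordered, that they increase with the concentration, and that they are unique up to rotations for all but countably many concentrations. Finally, biaxial critical points and non-uniform critical points with polyhedral symmetry are shown to be unstable.
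\end{abstract}

\section{Introduction}

This paper is concerned with the symmetry of the equilibrium states in Onsager's theory of nematic liquid crystals \cite{Onsager}. The directions of long thin rods in $\RR^n$, $n\ge3$, are described by a probability density $f$ with respect to the uniform distribution $\sigma$ on the unit sphere $\Sp$. At a concentration proportional to $\lambda>0$, the equilibrium states are the minimizers of the {\it free energy}
\begin{equation}\label{eq:Onsager}
\cF_\lambda(f):=\int\limits_{\Sp}f\log f\,\dint\sigma+\frac\lambda2\int\limits_{\Sp}\int\limits_{\Sp}[u,v]\,f(u)f(v)\,\sigma(\dint u)\,\sigma(\dint v)\,,
\end{equation}
where $[u,v]:=\sqrt{1-\lan u,v\ran^2}$ is the sine of the angle between $u$ and $v$. The first term favours disorder, and the second one favours alignment. For $n=3$, Onsager inserted a family of axially symmetric trial densities and predicted a transition from the uniform state to an ordered one. Axial symmetry has been the standard assumption on the ordered state ever since. To our knowledge, whether the minimizers of \eqref{eq:Onsager} really have this symmetry has remained an open problem; see \cite{Ball,Vollmer} for the mathematical background.

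The question has been answered for the simplified model of Maier and Saupe, in which $[u,v]$ is replaced by $[u,v]^2$. There the Euler--Lagrange equation is finite-dimensional, and for $n=3$ all its solutions are axially symmetric, as shown by Fatkullin and Slastikov \cite{FS}, Liu, Zhang and Zhang \cite{LZZ}, and Zhou, Wang, Forest and Wang \cite{ZWFW}. For Onsager's own kernel, the known symmetry results are of a local nature. Kayser and Ravech\'e \cite{KR} studied the axially symmetric branch which bifurcates from the uniform density. Vollmer \cite{Vollmer} analysed this bifurcation rigorously without a symmetry assumption, and proved that the uniform density is the only critical point for small $\lambda$. Ball \cite{Ball} showed that \eqref{eq:Onsager} has critical points which are {\it not} axially symmetric, so that the Euler--Lagrange equation alone cannot decide the matter. Spherical rearrangement \cite{BT} does not decide it either, since it requires a kernel which is monotone in $\lan u,v\ran$, whereas $[u,v]$ is even.

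Our starting point comes from stochastic geometry. The double integral in \eqref{eq:Onsager} is, up to a factor, the {\it proximity} of a stationary Poisson line process with directional density $f$, that is, the mean number per unit volume of pairs of lines passing close to each other \cite{Schneider99}. Hug, Th\"ale and Weil \cite{HTW} study this quantity by means of the associated zonoid $Z_f$. They express the proximity through the intrinsic volume $V_2(Z_f)$ and its directional refinement through an area measure of $Z_f$. Uniqueness questions for directional distributions are then carried, by an integral transform, to a convex body, answered there, and carried back. Our passage from densities to potentials resembles this transfer. The free energy is the entropy term plus $\lambda V_2(Z_f)$, and the first variation of $V_2(Z_f)$ is the support function of a second zonoid $M_f$. Instead of rearranging $f$, we modify this support function.

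\medskip

Section \ref{sec:prelim} collects the notation and describes the zonoids and the power series of their support functions. In Section \ref{sec:symmetry} we prove that all minimizers are axially symmetric whenever the kernel is a constant minus a power series in $\lan u,v\ran$ with non-negative coefficients (Theorem \ref{thm:general}). The point is that replacing all coefficients of the potential by their absolute values does not increase a dual energy, and that this holds in {\it every} orthonormal frame. Section \ref{sec:minimizers} is devoted to Onsager's kernel. Theorem \ref{thm:main} solves the problem stated above: each minimizer of \eqref{eq:Onsager} is uniform or is a strictly increasing function of $|\lan u,e\ran|$ for some $e\in\Sp$. Theorem \ref{thm:order} shows that the minimizers form a chain which increases with $\lambda$, and that they are unique up to rotations for all but countably many $\lambda$. In Section \ref{sec:stable} we turn to metastable states. Theorem \ref{thm:stable} gives the conclusion of Theorem \ref{thm:main} for every stable critical point having the mirror symmetries of a box. In particular, there is no metastable biaxial nematic state. We do not settle the case of local minimizers without these mirror symmetries.

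Some ingredients are borrowed from other areas. The dual energy is an instance of Toland's duality \cite{Toland}. Passing to absolute values of coefficients is the mechanism behind the first Griffiths inequality \cite{Griffiths,Ginibre}. The comparison of minimizers follows Topkis's argument for submodular functions \cite{Topkis}, and the last section uses reasoning of Perron--Frobenius type.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation.} We fix $n\ge3$. Integrals without a specified domain extend over $\Sp$, and $\Delta$ is the spherical Laplace operator. A {\it density} is a measurable function $f\ge0$ on $\Sp$ with $\int f\,\dint\sigma=1$, and we put $H(f):=\int f\log f\,\dint\sigma\in[0,\infty]$. The density $f\equiv1$ is called {\it uniform}. A density is {\it prolate} with axis $e\in\Sp$ if it is a strictly increasing function of $|\lan u,e\ran|$.

A {\it frame} is an ordered orthonormal basis $(e_1,\ldots,e_n)$ of $\RR^n$. Given a frame, we write $u_i:=\lan u,e_i\ran$ and $u^\alpha:=u_1^{\alpha_1}\cdots u_n^{\alpha_n}$ for $\alpha\in\NN_0^n$. As usual, $|\alpha|:=\alpha_1+\ldots+\alpha_n$ and $\alpha!:=\alpha_1!\cdots\alpha_n!$. The {\it open positive orthant} of the frame is the set of all $u\in\Sp$ with $u_1,\ldots,u_n>0$. The {\it moments} of an integrable function $p$ are
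$$m_\alpha(p):=\int u^\alpha p(u)\,\sigma(\dint u)\,.$$
For $p\equiv1$ we have
\begin{equation}\label{eq:moments}
m_\alpha(1)>0\ \text{ if all $\alpha_i$ are even}\,,\qquad m_\alpha(1)=0\ \text{ otherwise}\,.
\end{equation}

\paragraph{Associated zonoids.} For notions from convex geometry we refer to \cite{Schneider}. With a density $f$ we associate the convex bodies $Z_f$ and $M_f$ with support functions
$$h(Z_f,u):=\frac12\int|\lan u,v\ran|\,f(v)\,\sigma(\dint v)\,,\qquad h(M_f,u):=\int[u,v]\,f(v)\,\sigma(\dint v)\,,\qquad u\in\Sp\,.$$
The body $Z_f$ is the zonoid used in \cite{HTW}. Since $[\,\cdot\,,v]$ is the support function of the unit ball of $v^\perp$, the body $M_f$ is an average of such balls. Hence it is a zonoid contained in the unit ball of $\RR^n$, and $h(M_f,\,\cdot\,)$ is even, takes values in $[0,1]$ and is $1$-Lipschitz. The formulae for intrinsic volumes of zonoids \cite[Section 5.3]{Schneider} give
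$$h(M_f,u)=V_1(Z_f|u^\perp)\,,\qquad V_2(Z_f)=\frac12\int h(M_f,u)\,f(u)\,\sigma(\dint u)\,,\qquad\cF_\lambda(f)=H(f)+\lambda V_2(Z_f)\,.$$
By \cite[Section 5.2]{HTW}, a stationary Poisson line process with intensity $\gamma$ and even directional density $f$ has proximity $\gamma^2\kappa_{n-2}\delta^{n-2}V_2(Z_f)$ at distance threshold $\delta$. Here $\kappa_{n-2}$ is the volume of the unit ball of $\RR^{n-2}$.

\paragraph{Admissible kernels.} We call a function $g:[-1,1]\to\RR$ {\it admissible} if
$$g(t)=\sum_{j\ge1}c_jt^j\qquad\text{with}\quad c_j\ge0\quad\text{and}\quad\sum_{j\ge1}c_j<\infty\,.$$
For integrable functions $p,q$ and a density $f$ we then define
$$Gp(u):=\int g(\lan u,v\ran)\,p(v)\,\sigma(\dint v)\,,\qquad B(p,q):=\int q\,Gp\,\dint\sigma\,,\qquad\cF^g_\lambda(f):=H(f)-\frac\lambda2B(f,f)\,.$$
The functional $\cF_\lambda^g$ has a minimizer. In fact, a minimizing sequence has bounded entropy and therefore a weakly convergent subsequence in $L^1(\sigma)$. Along this subsequence $H$ is lower semicontinuous and $B(f,f)$ converges, since $g$ is continuous.

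Onsager's model corresponds to $g(t)=1-\sqrt{1-t^2}$. This function is admissible, with $c_j=0$ for odd $j$ and
\begin{equation}\label{eq:coeff}
c_2=\frac12\,,\qquad c_{j+2}=\frac{j-1}{j+2}\,c_j\quad\text{for even }j\ge2\,.
\end{equation}
In this case $Gf=1-h(M_f,\,\cdot\,)$ and $\cF_\lambda=\cF^g_\lambda+\lambda/2$.

\paragraph{Power series.} Let $g$ be admissible and fix a frame. Put $c_0:=0$, $w_\alpha:=c_{|\alpha|}|\alpha|!/\alpha!$ and $I:=\{\alpha\in\NN_0^n:w_\alpha>0\}$. By the multinomial theorem,
\begin{equation}\label{eq:expansion}
g(\lan u,v\ran)=\sum_{\alpha\in I}w_\alpha u^\alpha v^\alpha\qquad\text{and}\qquad\sum_{|\alpha|=j}w_\alpha(u^\alpha)^2=c_j\,,\qquad u,v\in\Sp\,.
\end{equation}
Let $\cH$ be the Hilbert space of real families $a=(a_\alpha)_{\alpha\in I}$ with scalar product $(a,b):=\sum w_\alpha a_\alpha b_\alpha$ and norm $\|\cdot\|$. We write $|a|:=(|a_\alpha|)_{\alpha\in I}$ and
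$$\phi_a(u):=\sum_{\alpha\in I}w_\alpha a_\alpha u^\alpha\,,\qquad u\in\Sp\,.$$
The Cauchy--Schwarz inequality and \eqref{eq:expansion} yield $\sum_{|\alpha|\ge N}w_\alpha|a_\alpha u^\alpha|\le\|a\|(\sum_{j\ge N}c_j)^{1/2}$. Thus the series converges absolutely and uniformly, and $\phi_a$ is continuous. If $p$ is integrable, then $m(p):=(m_\alpha(p))_{\alpha\in I}$ belongs to $\cH$, by \eqref{eq:expansion} and Minkowski's integral inequality. Termwise integration gives
\begin{equation}\label{eq:dictionary}
Gp=\phi_{m(p)}\,,\qquad\int\phi_a\,p\,\dint\sigma=(a,m(p))\,,\qquad B(p,q)=(m(p),m(q))\,.
\end{equation}

\paragraph{Infinitesimal rotations.} For $i\ne j$, the vector field $\xi_{ij}:=u_j\partial_i-u_i\partial_j$ generates the rotations in the plane spanned by $e_i$ and $e_j$. Let $p$ be a Lipschitz function on $\Sp$. Then $\xi_{ij}p$ exists almost everywhere and is bounded. Since $\sigma$ is rotation invariant and $G$ commutes with rotations, dominated convergence shows that
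\begin{equation}\label{eq:commute}
\int\xi_{ij}p\,\dint\sigma=0\qquad\text{and}\qquad\xi_{ij}(Gp)=G(\xi_{ij}p)\,.
\end{equation}

\section{A symmetry result}\label{sec:symmetry}

In this section, $g$ is an arbitrary admissible function and $\lambda>0$. We first transfer the minimization from densities to potentials. For a fixed frame and $a\in\cH$, let
$$J(a):=\frac\lambda2\|a\|^2-\log\int e^{\lambda\phi_a}\,\dint\sigma\qquad\text{and}\qquad f_a:=\frac{e^{\lambda\phi_a}}{\int e^{\lambda\phi_a}\,\dint\sigma}\,.$$

\begin{lemma}\label{lem:dual}
If $f$ minimizes $\cF^g_\lambda$, then $m(f)$ minimizes $J$ on $\cH$, and almost everywhere
\begin{equation}\label{eq:EL}
f=\frac{e^{\lambda Gf}}{\int e^{\lambda Gf}\,\dint\sigma}\,.
\end{equation}
\end{lemma}

\begin{proof}
For every density $p$ with $H(p)<\infty$ and every $a\in\cH$, we have
\begin{equation}\label{eq:identity}
\cF^g_\lambda(p)+\frac\lambda2\|a-m(p)\|^2=J(a)+\int p\log\frac p{f_a}\,\dint\sigma\,,
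\end{equation}
because by \eqref{eq:dictionary} both sides are equal to $H(p)+\frac\lambda2\|a\|^2-\lambda\int\phi_a\,p\,\dint\sigma$. The choice $p=f_a$ shows that $J(a)\ge\cF^g_\lambda(f_a)\ge\cF^g_\lambda(f)$ for all $a\in\cH$. Now choose $p=f$ and $a=m(f)$. The last integral in \eqref{eq:identity} is non-negative, and it vanishes only if $f=f_a$ almost everywhere. Hence $J(m(f))=\cF^g_\lambda(f)$ and $f=f_{m(f)}$. Since $\phi_{m(f)}=Gf$, this proves both assertions.
\end{proof}

From now on, a minimizer is identified with its continuous version given by \eqref{eq:EL}. The next lemma takes the place of a rearrangement inequality.

\begin{lemma}\label{lem:signs}
For every $a\in\cH$ we have $J(|a|)\le J(a)$. If equality holds, then there is some $\varepsilon\in\{-1,1\}^n$ such that $\varepsilon^\alpha a_\alpha=|a_\alpha|$ for all $\alpha\in I$.
\end{lemma}

\begin{proof}
The families $a$ and $|a|$ have the same norm. Expanding the exponential function, we get
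\begin{equation}\label{eq:series}
\int e^{\lambda\phi_a}\,\dint\sigma=1+\sum_{r\ge1}\frac{\lambda^r}{r!}\sum_{\alpha^1,\ldots,\alpha^r\in I}w_{\alpha^1}\cdots w_{\alpha^r}\,a_{\alpha^1}\cdots a_{\alpha^r}\,m_{\alpha^1+\ldots+\alpha^r}(1)\,.
\end{equation}
The series converges absolutely, since $\sum w_\alpha|a_\alpha u^\alpha|$ is bounded on $\Sp$. By \eqref{eq:moments}, replacing $a$ by $|a|$ replaces each term by its absolute value. This proves the inequality.

Suppose that equality holds, so that no term in \eqref{eq:series} is negative. Let $\Sigma:=\{\alpha\in I:a_\alpha\ne0\}$, and let $\bar\alpha\in\mathbb F_2^n$ denote the residue of $\alpha$ modulo $2$. By \eqref{eq:moments},
\begin{equation}\label{eq:relation}
a_{\alpha^1}\cdots a_{\alpha^r}>0\qquad\text{whenever }\alpha^1,\ldots,\alpha^r\in\Sigma\text{ and }\bar\alpha^1+\ldots+\bar\alpha^r=0\,.
\end{equation}
On the subspace of $\mathbb F_2^n$ spanned by $\{\bar\alpha:\alpha\in\Sigma\}$ we define
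$$\chi(\bar\alpha^1+\ldots+\bar\alpha^r):=\operatorname{sgn}(a_{\alpha^1}\cdots a_{\alpha^r})\,,\qquad\alpha^1,\ldots,\alpha^r\in\Sigma\,.$$
Applying \eqref{eq:relation} to the concatenation of two representations of the same vector, we see that $\chi$ is well defined. It is a homomorphism into $\{-1,1\}$, and it extends to a homomorphism on $\mathbb F_2^n$. Every such homomorphism has the form $\bar\alpha\mapsto\varepsilon^\alpha$ with $\varepsilon\in\{-1,1\}^n$. Thus $\operatorname{sgn}a_\alpha=\varepsilon^\alpha$ for all $\alpha\in\Sigma$.
\end{proof}

In a single frame, Lemma \ref{lem:signs} only restricts the signs of the moments of a minimizer. Symmetry follows because the frame is arbitrary.

\begin{theorem}\label{thm:general}
Let $g$ be admissible, let $\lambda>0$, and let $f$ be a minimizer of $\cF^g_\lambda$. Let $e\in\Sp$ be a point where $f$ attains its maximum.
\begin{itemize}
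\item[\rm (a)] In every frame with $\lan e,e_i\ran\ge0$ for $i=1,\ldots,n$, we have $m_\alpha(f)\ge0$ for all $\alpha\in I$.
\item[\rm (b)] The density $f$ is invariant under all orthogonal maps which fix $e$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) First suppose that $e$ lies in the open positive orthant of the frame, and put $a:=m(f)$. By Lemma \ref{lem:dual}, $a$ minimizes $J$. Hence equality holds in Lemma \ref{lem:signs}, and we obtain signs $\varepsilon_1,\ldots,\varepsilon_n$. Let $e':=\sum_i\varepsilon_i\lan e,e_i\ran e_i\in\Sp$. By \eqref{eq:EL}, the function $Gf=\phi_a$ attains its maximum at $e$. Therefore
$$\sum_{\alpha\in I}w_\alpha a_\alpha e^\alpha=\phi_a(e)\ge\phi_a(e')=\sum_{\alpha\in I}w_\alpha\varepsilon^\alpha a_\alpha e^\alpha=\sum_{\alpha\in I}w_\alpha|a_\alpha|e^\alpha\,.$$
Since $w_\alpha e^\alpha>0$, it follows that $a_\alpha\ge0$ for all $\alpha\in I$. A frame with $\lan e,e_i\ran\ge0$ for all $i$ is a limit of frames whose open positive orthant contains $e$. Each moment depends continuously on the frame, and so (a) holds in general.

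(b) Let $e_1$ be any unit vector orthogonal to $e$, and complete it to a frame with $e_n=e$. Part (a) applies both to $(e_1,e_2,\ldots,e_n)$ and to $(-e_1,e_2,\ldots,e_n)$. If $\alpha\in I$ and $\alpha_1$ is odd, then the moments $m_\alpha(f)$ in these two frames are negatives of each other, and hence they vanish. Consequently $Gf=\phi_{m(f)}$ is invariant under the reflection in $e_1^\perp$. By \eqref{eq:EL}, so is $f$. These reflections generate the group of orthogonal maps fixing $e$.
\end{proof}

\begin{remark}\rm
Apart from Onsager's kernel, Theorem \ref{thm:general} covers the kernels $[u,v]^s$ with $0<s\le2$ and $\sqrt{1-\eta\lan u,v\ran^2}$ with $0<\eta\le1$, the polar kernel $-\lan u,v\ran$, and all non-negative linear combinations of these.
\end{remark}

\section{Minimizers}\label{sec:minimizers}

In the rest of the paper, $g(t)=1-\sqrt{1-t^2}$. Then $I$ consists of all multi-indices of positive even order, and \eqref{eq:EL} reads
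\begin{equation}\label{eq:ELzonoid}
\log f=-\lambda\,h(M_f,\,\cdot\,)+\text{const}\,.
\end{equation}
By the properties of $M_f$, every density satisfying \eqref{eq:ELzonoid} is even and takes values in $[e^{-\lambda},e^\lambda]$, and its logarithm is $\lambda$-Lipschitz.

\subsection{Uniaxial order}

If a density $f$ is invariant under the orthogonal maps fixing $e$, its {\it order parameter} is
$$S(f):=\int Y(\lan u,e\ran)\,f(u)\,\sigma(\dint u)\,,\qquad\text{where}\quad Y(t):=\frac{nt^2-1}{n-1}\,.$$
The second moment matrix of such a density is a linear combination of the identity and $e\otimes e$. Computing its trace and its value at $(e,e)$, we find that
\begin{equation}\label{eq:second}
\int\lan u,x\ran\lan u,y\ran\,f(u)\,\sigma(\dint u)=S(f)\,\lan e,x\ran\lan e,y\ran\qquad\text{for }x\perp y\,.
\end{equation}
The following theorem is our main result.

\begin{theorem}\label{thm:main}
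Let $n\ge3$ and $\lambda>0$. Every minimizer $f$ of Onsager's free energy \eqref{eq:Onsager} is uniform or prolate. In the second case $S(f)>0$, and if $e$ is the axis of $f$, then $\log f(u)-\frac\lambda2S(f)\lan u,e\ran^2$ is a non-decreasing function of $|\lan u,e\ran|$.
\end{theorem}

\begin{proof}
Let $e$ be a maximum point of $f$. Since $f$ is even, Theorem \ref{thm:general} (b) shows that $f(u)$ depends only on $|\lan u,e\ran|$. Fix a unit vector $v\perp e$ and put $u(\theta):=(\cos\theta)\,e+(\sin\theta)\,v$.

Let $0\le\theta<\theta'\le\pi/2$, and write $\mu:=(\theta'+\theta)/2$ and $\delta:=(\theta'-\theta)/2$. Choose a frame with $e_1=u(\mu-\pi/2)$ and $e_n=u(\mu)$. Then $e=(\sin\mu)\,e_1+(\cos\mu)\,e_n$, so that Theorem \ref{thm:general} (a) applies. Moreover,
$$u(\theta)=(\sin\delta)\,e_1+(\cos\delta)\,e_n\,,\qquad u(\theta')=-(\sin\delta)\,e_1+(\cos\delta)\,e_n\,.$$
Hence
$$Gf(u(\theta))-Gf(u(\theta'))=2\sum_{\alpha\in I,\ \alpha_1\text{ odd}}w_\alpha\,m_\alpha(f)\,u(\theta)^\alpha\,,$$
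and all terms of this sum are non-negative. For $\alpha=(1,0,\ldots,0,1)$ we have $w_\alpha=1$, and \eqref{eq:second} gives $m_\alpha(f)=S(f)\sin\mu\cos\mu$. In particular $S(f)\ge0$. Keeping only this term, we obtain
$$\log f(u(\theta))-\log f(u(\theta'))\ge\frac\lambda2\,S(f)\sin(2\mu)\sin(2\delta)=\frac\lambda2\,S(f)\,(\cos^2\theta-\cos^2\theta')\,.$$
This is the asserted monotonicity. It shows that $f$ is a non-decreasing function of $|\lan u,e\ran|$. If $f$ is not constant, then $S(f)$ is the covariance under $\sigma$ of this function and a strictly increasing function of $|\lan u,e\ran|$. Thus $S(f)>0$, and the last display shows that $f$ is prolate.
\end{proof}

\begin{remark}\rm
For a prolate minimizer $f$, the zonoids $Z_f$ and $M_f$ are bodies of revolution. By \eqref{eq:ELzonoid}, the nematic axis is the only direction of minimal width of $M_f$. The directions of the common perpendiculars of close lines are distributed according to the normalized second area measure of $Z_f$, see \cite[Section 5.2]{HTW}. Hence their distribution is axially symmetric as well.
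\end{remark}

\subsection{Comparison and uniqueness}

We now fix a frame and rotate all minimizers so that their axis is $e_n$. A function on $\Sp$ is called {\it zonal} if it depends only on $|u_n|$. We also regard it as an even function of $t=u_n\in[-1,1]$. The density of $u_n$ under $\sigma$ is denoted by $\varrho(t)$; it is proportional to $(1-t^2)^{(n-3)/2}$. For a bounded zonal function $p$ with $\int p\,\dint\sigma=0$, we put
$$\tau_p(t):=\int\limits_{\{|u_n|>t\}}p\,\dint\sigma=2\int\limits_t^1p(s)\varrho(s)\,\dint s\,,\qquad t\in[0,1]\,.$$
Since $\tau_p(0)=\tau_p(1)=0$, integration by parts gives
\begin{equation}\label{eq:parts}
\int Fp\,\dint\sigma=\int\limits_0^1F'(t)\,\tau_p(t)\,\dint t
\end{equation}
for zonal functions $F$ which are Lipschitz in $t$. Let $\cC$ be the cone of all such $p$ with $\tau_p\ge0$, where functions which agree almost everywhere are identified. For bounded zonal densities we write $f_1\preceq f_2$ if $f_2-f_1\in\cC$. This means that $|u_n|$ is stochastically larger under $f_2$ than under $f_1$. By \eqref{eq:parts},
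\begin{equation}\label{eq:strict}
f_1\preceq f_2\ \text{ and }\ f_1\ne f_2\qquad\text{imply}\qquad S(f_1)<S(f_2)\,.
\end{equation}
Theorem \ref{thm:main} shows that $1\preceq f$ for every minimizer $f$.

The next lemma uses a special feature of the zonoid $M_f$. Its first area measure has a density proportional to
$$(\Delta+n-1)\,h(M_f,u)=(n-2)\int[u,v]^{-1}f(v)\,\sigma(\dint v)\,,$$
and the kernel $(1-t^2)^{-1/2}$ again has non-negative Taylor coefficients. To avoid the singularity, we prove and use a truncated form of this identity.

\begin{lemma}\label{lem:positive}
If $p,q\in\cC\setminus\{0\}$, then $B(p,q)>0$.
\end{lemma}

\begin{proof}
Let $P$ be a zonal function with
$$P'(t)=\frac{\tau_p(t)}{2(1-t^2)\varrho(t)}\ge0\,,\qquad0<t<1\,.$$
Since $p$ is bounded, so is $P'$, and $P$ is Lipschitz. For a smooth zonal function $F$, it follows from \eqref{eq:parts} that
\begin{equation}\label{eq:poisson}
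\int Fp\,\dint\sigma=\int\lan\nabla F,\nabla P\ran\,\dint\sigma=-\int P\,\Delta F\,\dint\sigma\,.
\end{equation}
Averaging over the orthogonal maps which preserve $\{e_n,-e_n\}$, we see that the outer terms in \eqref{eq:poisson} agree for every smooth function $F$.

For even $j\ge2$, define $T_jP(u):=\int\lan u,v\ran^jP(v)\,\sigma(\dint v)$. This is a zonal function, and a polynomial in $t$. We have $\xi_{n1}P(v)=v_1P'(v_n)$. Hence \eqref{eq:commute}, applied to the admissible function $t^j$, yields
$$u_1\,(T_jP)'(u_n)=\sum_{|\alpha|=j}\frac{j!}{\alpha!}\,u^\alpha\int v^\alpha\,v_1P'(v_n)\,\sigma(\dint v)\,.$$
The function $P'$ is odd. So the last integral vanishes unless $\alpha_1$ and $\alpha_n$ are odd and all other $\alpha_i$ are even. In that case it is positive, because $P'\ge0$ on $(0,1)$ and $P'\not\equiv0$. Evaluating at points of the open positive orthant, we get $(T_jP)'>0$ on $(0,1)$. Thus \eqref{eq:parts} gives
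\begin{equation}\label{eq:Tj}
\int q\,T_jP\,\dint\sigma>0\qquad\text{for all even }j\ge2\,.
\end{equation}

Let $N\ge4$ be even and $g_N(t):=\sum_{j\le N}c_jt^j$. With respect to the variable $v$, we have
$$\Delta\lan u,v\ran^j=j(j-1)\lan u,v\ran^{j-2}-j(j+n-2)\lan u,v\ran^j\,.$$
Together with \eqref{eq:coeff}, this gives
$$-\Delta g_N(\lan u,v\ran)=-1+\sum_{2\le j<N}\big(j(n-2)+1\big)c_j\lan u,v\ran^j+N(N+n-2)c_N\lan u,v\ran^N\,.$$
We apply \eqref{eq:poisson} with $F=g_N(\lan u,\,\cdot\,\ran)$, multiply by $q(u)$ and integrate. The constant term does not contribute, since $\int q\,\dint\sigma=0$. By \eqref{eq:Tj} we may drop all terms with $j>2$, and we obtain
$$\int\!\!\int g_N(\lan u,v\ran)\,p(v)q(u)\,\sigma(\dint v)\,\sigma(\dint u)\ge\frac{2n-3}2\int q\,T_2P\,\dint\sigma>0\,.$$
The lower bound is independent of $N$, and $g_N\to g$ uniformly as $N\to\infty$.
\end{proof}

\begin{theorem}\label{thm:order}
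Let $0<\lambda_1\le\lambda_2$, and let $f_i$ be a minimizer of $\cF_{\lambda_i}$ with axis $e_n$, for $i=1,2$.
\begin{itemize}
\item[\rm (a)] If $\lambda_1<\lambda_2$, then $f_1\preceq f_2$. Moreover, $S(f_1)<S(f_2)$ unless both densities are uniform.
\item[\rm (b)] If $\lambda_1=\lambda_2$, then $f_1\preceq f_2$ or $f_2\preceq f_1$.
\item[\rm (c)] For all but countably many $\lambda>0$, the minimizer of $\cF_\lambda$ is unique up to rotations.
\end{itemize}
\end{theorem}

\begin{proof}
Put $D_i:=\tau_{f_i-1}\ge0$ and $A:=\{u\in\Sp:D_1(|u_n|)>D_2(|u_n|)\}$. Let $f_\wedge$ be equal to $f_2$ on $A$ and to $f_1$ outside $A$. Let $f_\vee$ be equal to $f_1$ on $A$ and to $f_2$ outside $A$. Define
$$p:=(f_1-f_2)\mathbf 1_A\,,\qquad q:=(f_2-f_1)\mathbf 1_{\Sp\setminus A}\,,\qquad r:=f_\wedge-1\,.$$
We use the chain rule for the positive part of the absolutely continuous function $D_1-D_2$, which vanishes at $0$ and at $1$. It shows that $p,q,r$ have mean zero and that
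$$\tau_p=(D_1-D_2)_+\,,\qquad\tau_q=(D_2-D_1)_+\,,\qquad\tau_r=\min\{D_1,D_2\}\,.$$
Hence $p,q,r\in\cC$. Furthermore,
$$f_\wedge=1+r\,,\qquad f_1=1+r+p\,,\qquad f_2=1+r+q\,,\qquad f_\vee=1+r+p+q\,.$$
In particular, $f_\wedge$ and $f_\vee$ are densities. By construction, $H(f_\wedge)+H(f_\vee)=H(f_1)+H(f_2)$. Since $G1$ is constant, every density $f$ satisfies
\begin{equation}\label{eq:relative}
\cF_\lambda(f)-\cF_\lambda(1)=H(f)-\frac\lambda2B(f-1,f-1)\,.
\end{equation}
The minimality of $f_1$ and $f_2$ now yields
\begin{align*}
0&\le\cF_{\lambda_1}(f_\wedge)-\cF_{\lambda_1}(f_1)+\cF_{\lambda_2}(f_\vee)-\cF_{\lambda_2}(f_2)\\
&=-(\lambda_2-\lambda_1)\Big(B(p,r)+\frac12B(p,p)\Big)-\lambda_2B(p,q)\,.
\end{align*}
We apply Lemma \ref{lem:positive}. If $\lambda_1=\lambda_2$, then $p=0$ or $q=0$, which is (b). If $\lambda_1<\lambda_2$, then $p=0$, that is, $f_1\preceq f_2$. If in this case $f_1=f_2$, then \eqref{eq:ELzonoid} holds with two different values of $\lambda$. This forces $h(M_{f_1},\,\cdot\,)$ to be constant, and hence $f_1=1$. Otherwise \eqref{eq:strict} applies. This proves (a).

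Suppose that $\cF_\lambda$ has two minimizers which are not rotations of each other. By (b) and \eqref{eq:strict}, their order parameters are the endpoints of a non-empty open interval. By (a), the intervals belonging to different values of $\lambda$ are disjoint. This proves (c).
\end{proof}

We can now describe the phase diagram. Let $\beta:=\int[u,v]\,\sigma(\dint v)$ and $\lambda_*:=(n^2-1)/\beta$. For $n=3$ this is the classical bifurcation value $32/\pi$. That the transition takes place below $\lambda_*$ and is discontinuous follows from a known argument, compare \cite{CP}, which we include for completeness. The new part is the description of the ordered phase.

\begin{corollary}\label{cor:phase}
There is a number $\lambda_c\in[1,\lambda_*)$ with the following properties. For $\lambda<\lambda_c$, the uniform density is the only minimizer of $\cF_\lambda$. For $\lambda=\lambda_c$, the uniform density and some prolate density are minimizers. For $\lambda>\lambda_c$, all minimizers are prolate, and their order parameters increase strictly with $\lambda$ and are bounded away from zero.
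\end{corollary}

\begin{proof}
Let $\lambda_c$ be the supremum of all $\lambda$ for which the uniform density is a minimizer. We have $B(f-1,f-1)\le\|f-1\|_{L^1}^2\le2H(f)$, by $0\le g\le1$ and Pinsker's inequality. Thus \eqref{eq:relative} gives $\lambda_c\ge1$.

By the Funk--Hecke formula, the kernel $\lan u,v\ran^{2k}$ acts on spherical harmonics of degree $2i\le2k$ as multiplication by
$$\frac{(2k)!\,\Gamma(n/2)}{4^k\,(k-i)!\,\Gamma(k+i+n/2)}\,,$$
and it annihilates all other harmonics. This number decreases in $i$. Hence the largest eigenvalue of $G$ on functions with mean zero belongs to degree two. Since $\int[u,v]\lan u,v\ran^2\sigma(\dint v)=\beta/(n+1)$, this eigenvalue is
$$-\int[u,v]\,Y(\lan u,v\ran)\,\sigma(\dint v)=\frac\beta{n^2-1}=\frac1{\lambda_*}\,.$$
For $f=1+\eta Y(u_n)$ and $\eta\downarrow0$, we therefore get from \eqref{eq:relative} that
$$\cF_{\lambda_*}(f)-\cF_{\lambda_*}(1)=-\frac{\eta^3}6\int Y(u_n)^3\,\sigma(\dint u)+O(\eta^4)\,,\qquad\int Y(u_n)^3\,\sigma(\dint u)=\frac{8(n-2)}{(n-1)^2(n+2)(n+4)}\,.$$
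So \eqref{eq:relative} is negative for some $f$ and some $\lambda<\lambda_*$, and then also for all larger $\lambda$. Thus $\lambda_c<\lambda_*$. By continuity, the uniform density minimizes $\cF_{\lambda_c}$.

Let $f_j$ be minimizers for a sequence $\lambda_j\downarrow\lambda_c$. They are not uniform. They are uniformly bounded and uniformly Lipschitz, so a subsequence converges uniformly to a minimizer $f_c$ of $\cF_{\lambda_c}$. If $f_c$ were uniform, then along this subsequence
$$\cF_{\lambda_j}(f_j)-\cF_{\lambda_j}(1)\ge\frac12\Big(1-o(1)-\frac{\lambda_j}{\lambda_*}\Big)\|f_j-1\|_{L^2}^2>0$$
for large $j$, which is impossible. Hence $f_c$ is prolate by Theorem \ref{thm:main}. The remaining assertions follow from Theorem \ref{thm:main} and from Theorem \ref{thm:order} (a), by comparison with the minimizers $1$ and $f_c$ of $\cF_{\lambda_c}$.
\end{proof}

\begin{remark}\rm
One expects that $\lambda_c$ is the only exceptional value in Theorem \ref{thm:order} (c). Our argument does not exclude further jumps between two prolate states.
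\end{remark}

\section{Stable critical points}\label{sec:stable}

A {\it critical point} of $\cF_\lambda$ is a density $f$ satisfying \eqref{eq:ELzonoid}. It is called {\it stable} if the second variation is non-negative, that is, if
\begin{equation}\label{eq:stable}
\lambda\,B(p,p)\le\int\frac{p^2}f\,\dint\sigma\qquad\text{for all bounded measurable $p$ with }\int p\,\dint\sigma=0\,.
\end{equation}
A critical point which is a local minimizer with respect to the uniform norm, or with respect to any $L^s$-norm, is stable. Theorem \ref{thm:main} says nothing about such states, because the passage from $a$ to $|a|$ is not a small perturbation. However, the sign argument can be applied to the second variation.

\begin{lemma}\label{lem:PF}
Let $f$ be a stable critical point of $\cF_\lambda$, and let $\xi$ be one of the vector fields $\xi_{ij}$ of some frame. Fix a frame, possibly a different one, and a set $\Lambda\subset I$ such that, in this frame,
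\begin{itemize}
\item[\rm (i)] $m_\alpha(f)=0$ and $m_{\alpha+\alpha'}(f)>0$ for all $\alpha,\alpha'\in\Lambda$,
\item[\rm (ii)] $m_\alpha(\xi f)=0$ for all $\alpha\in I\setminus\Lambda$.
\end{itemize}
Then $\xi f$ is continuous. It either vanishes identically or has a constant strict sign on the open positive orthant of the fixed frame.
\end{lemma}

\begin{proof}
Let $a\in\cH$ satisfy $\int\phi_af\,\dint\sigma=0$, and put $p:=\phi_af$. Then \eqref{eq:dictionary} and \eqref{eq:stable} yield
$$\int\phi_a^2f\,\dint\sigma=(a,m(p))\le\|a\|\,B(p,p)^{1/2}\le\|a\|\Big(\frac1\lambda\int\phi_a^2f\,\dint\sigma\Big)^{1/2}\,,$$
so that
\begin{equation}\label{eq:dualstable}
\lambda\int\phi_a^2f\,\dint\sigma\le\|a\|^2\,.
\end{equation}
The density $f$ is Lipschitz, and we put $b:=m(\xi f)$. Differentiating \eqref{eq:EL} and using \eqref{eq:commute}, we get $\xi f=\lambda f\,G(\xi f)=\lambda f\phi_b$. In particular, $\xi f$ is continuous, and
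$$\lambda\int\phi_b^2f\,\dint\sigma=\int\phi_b\,\xi f\,\dint\sigma=\|b\|^2\,.$$
By (ii), $b$ vanishes outside $\Lambda$. By (i), we have $\int\phi_{|b|}f\,\dint\sigma=0$, so that \eqref{eq:dualstable} applies to $a=|b|$. Hence
$$0\ge\int\phi_{|b|}^2f\,\dint\sigma-\int\phi_b^2f\,\dint\sigma=\sum_{\alpha,\alpha'\in\Lambda}w_\alpha w_{\alpha'}\big(|b_\alpha b_{\alpha'}|-b_\alpha b_{\alpha'}\big)\,m_{\alpha+\alpha'}(f)\,.$$
By (i) again, all non-zero entries of $b$ have the same sign. The assertion now follows from $\xi f=\lambda f\phi_b$.
\end{proof}

\begin{theorem}\label{thm:stable}
Let $n\ge3$ and $\lambda>0$. Let $f$ be a stable critical point of $\cF_\lambda$ which is invariant under the reflections in the $n$ coordinate hyperplanes of some frame. Then $f$ is uniform or prolate.
\end{theorem}

\begin{proof}
We first work in the given frame. For $i\ne j$, let $\Lambda$ consist of all $\alpha$ whose odd entries are precisely $\alpha_i$ and $\alpha_j$. Condition (i) of Lemma \ref{lem:PF} holds, because $f$ is positive and even in each coordinate. Condition (ii) holds for $\xi=\xi_{ij}$, because $\xi_{ij}f$ is odd in $u_i$ and in $u_j$ and even in the other coordinates.

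If all functions $\xi_{ij}f$ vanish, then $f$ is uniform. Otherwise, since $\xi_{ji}=-\xi_{ij}$, we can number the axes so that
\begin{equation}\label{eq:xi12}
\xi_{12}f>0\qquad\text{on the open positive orthant}\,.
\end{equation}
Write $(u_1,u_2)=(\rho\cos\theta,\rho\sin\theta)$. Then $\xi_{12}=-\partial_\theta$, so that $f$ is strictly decreasing in $\theta\in(0,\pi/2)$ if $\rho,u_3,\ldots,u_n>0$. Let $R$ be the reflection which interchanges $u_1$ and $u_2$. Using the mirror symmetries of $f$, we conclude that
\begin{equation}\label{eq:polar}
(u_1^2-u_2^2)\big(f(u)-f(Ru)\big)>0\qquad\text{for almost all }u\in\Sp\,.
\end{equation}

Now we pass to the frame with coordinates
$$x:=\frac{u_1+u_2}{\sqrt2}\,,\qquad y:=\frac{u_1-u_2}{\sqrt2}\,,\qquad u_3,\ldots,u_n\,.$$
Here $R$ is the map $y\mapsto-y$, and $2xy=u_1^2-u_2^2$. Fix $k\in\{3,\ldots,n\}$. Let $\Lambda$ be the set of all $\alpha$ such that $\alpha_1+\alpha_2$ is odd, $\alpha_k$ is odd, and $\alpha_l$ is even for $l\notin\{1,2,k\}$. We check the conditions of Lemma \ref{lem:PF} in the new frame, for the vector field $\xi=\xi_{2k}$ of the old frame.

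For $\alpha\in\Lambda$ we have $m_\alpha(f)=0$, since $f$ is even in $u_k$. For $\alpha,\alpha'\in\Lambda$, the monomial with exponent $\alpha+\alpha'$ is either $Q^2$ or $xy\,Q^2$, where $Q$ is a monomial in the new coordinates. In the first case its integral against $f$ is clearly positive. In the second case, the function $Q^2$ is invariant under $R$, and \eqref{eq:polar} gives
$$\int xy\,Q^2f\,\dint\sigma=\frac14\int(u_1^2-u_2^2)\,Q^2\,(f-f\circ R)\,\dint\sigma>0\,.$$
This proves (i). The function $\xi_{2k}f$ is even in $u_1$ and odd in $u_2$, so it changes sign under $(x,y)\mapsto(-x,-y)$. It is also odd in $u_k$ and even in $u_l$ for $l\notin\{1,2,k\}$. This proves (ii).

Being odd in $u_2$, the function $\xi_{2k}f$ vanishes where $x=y$. The hyperplane $x=y$ meets the open positive orthant of the new frame. Hence Lemma \ref{lem:PF} shows that $\xi_{2k}f=0$ for $k=3,\ldots,n$. The corresponding rotations generate the group of all rotations fixing $e_1$. Therefore $f(u)=F(|u_1|)$ for some function $F$. Finally, \eqref{eq:xi12} states that $u_2F'(u_1)>0$ on the open positive orthant of the given frame. Thus $f$ is prolate with axis $e_1$.
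\end{proof}

In the physical case $n=3$ the hypothesis simplifies, because critical points are even. The reflections in two perpendicular planes then generate the third one, and a half-turn about an axis can be replaced by the reflection in the plane orthogonal to it. The rotation groups of the tetrahedron, the cube and the icosahedron contain the half-turns about three mutually perpendicular axes, and they leave no prolate density invariant. This gives the following consequence.

\begin{corollary}
Let $n=3$ and $\lambda>0$. A non-uniform critical point of $\cF_\lambda$ is unstable if it belongs to one of the following classes:
\begin{itemize}
\item[\rm (a)] it has two perpendicular mirror planes but is not axially symmetric;
\item[\rm (b)] it is axially symmetric but not prolate;
\item[\rm (c)] it is invariant under the rotation group of a Platonic solid.
\end{itemize}
\end{corollary}

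\end{document}
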